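\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Gm}{\mathbb{G}_{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\qf}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
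\newtheorem*{notations}{Notation}

\begin{document}
\title{Brumfiel's theorem with a linear exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brumfiel's theorem identifies the Witt ring of a real variety $V$ with the
$KO$-theory of its real points, up to $2$-primary torsion. Karoubi,
Schlichting and Weibel bounded the exponent of this torsion by an
exponential function of $d=\dim V$.

We prove that for the ring of regular functions on any variety with compact
real locus, the kernel has exponent at most $16d$ and the cokernel has
exponent~$2$. Linear growth is optimal. We also show that a continuous
isometry between two regular quadratic forms becomes a limit of regular
isometries after taking at most $16d$ copies.

For the Witt ring of $V$ itself, we show that the exponential bound of
Karoubi, Schlichting and Weibel for the map $W(V)\to WR(V)$ is optimal up to
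a constant factor.
\end{abstract}
\maketitle

\tableofcontents

Let $V$ be a quasi-projective variety of dimension $d$ over $\R$, and let
$V_\R$ be its space of real points. A nondegenerate symmetric bilinear form
on $V$ splits over $V_\R$ into a positive bundle $E_+$ and a negative bundle
$E_-$. The difference $[E_+]-[E_-]$ defines the signature map
\[
\gamma: W(V)\to KO(V_\R).
\]
Knebusch \cite{Knebusch} raised the problem of deciding how much topology is
seen by signatures. After the work of Mah\'e \cite{Mahe82} on connected
components, Brumfiel \cite{Brumfiel} proved that $\gamma$ becomes an
isomorphism when $2$ is inverted.

Karoubi, Schlichting and Weibel \cite{KSW} made this quantitative. They
factored $\gamma$ through a map $\theta:W(V)\to WR(V)$ to the Witt group of
Real vector bundles on $V(\C)$. They then killed the kernel and cokernel of
$\theta$ by a power of $2$ of size about $2^{d/2}$, and those of $\gamma$ by
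one of size about $2^{3d/2}$. Related bounds, also exponential in $d$, are due
to Jacobson \cite{Jacobson}, Lerbet \cite{Lerbet} and Benoist--Lerbet
\cite{BL}. Their prototype is Pfister's bound $2^d$ for sums of squares in
function fields \cite{Pfister}, which Mah\'e \cite{Mahe90} extended to rings.
At the other extreme, Xie \cite{Xie} has shown that $\gamma$ is an isomorphism
for spheres.

In this paper we ask how large the exponents have to be. The answer depends
on the functions which are allowed as coefficients of the forms. In real
algebraic geometry the usual choice is the ring $\cR(V)$ of {\it regular
functions}, that is, fractions whose denominator has no real zero \cite{BCR}.
The signature is still defined on $W(\cR(V))$, and the bounds of \cite{KSW}
pass to it by a direct limit. Our main result, Theorem \ref{main}, is that
when $V_\R$ is compact and $d\ge1$,
\[
\gamma: W(\cR(V))\to KO(V_\R)
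\]
has a cokernel of exponent $2$ and a kernel of exponent at most $16d$.
This applies to every projective variety, with arbitrary singularities.
The order of growth is the right one: for the $d$-dimensional torus the kernel
has an element of order greater than $d$. When $d$ is a power of $2$, the
kernel of the corresponding map on the Grothendieck-Witt group of the torus
has exponent {\it exactly} $2d$ (Theorem \ref{torus.exact}).

There is also an unstable version. If two forms over $\cR(V)$ are related by a
continuous isometry $u$, then for some $m\le16d$, depending only on $d$, the
orthogonal sum of $m$ copies of $u$ is a uniform limit of regular isometries
(Theorem \ref{approx}).

Nothing of the kind holds for $W(V)$. We show in Theorem \ref{theta.sharp} that
the best exponent for $\theta$ in dimension $d$ is $2^{d/2+O(1)}$, for the
kernel as well as for the cokernel, even if $V$ is smooth and affine.
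Example \ref{compact.exp} exhibits a unit $g$, which is a sum of $d+1$
squares on a variety with compact real locus, such that $\qf{1,-g}$ has
exponential order in $W(V)$ and linear order in $W(\cR(V))$. Thus the torsion
in the Witt ring of a ring is not controlled by the lengths of sums of squares
in the way it is for fields.

The proof of the linear bound rests on one step: {\it doubling the number of
variables only doubles the exponent}. We divide the variables into two halves,
and kill a class along the first half by passing to a finite cover of the
space of the second half. The cover may have very large even degree, but it
has a distinguished real sheet. The transfer of a form concentrated on this
sheet acts as multiplication by $2$, up to an error which only involves the
second half of the variables. The error is then killed by induction.

The tools for this are classical. They are Scharlau's transfer
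\cite{Scharlau}, the Fej\'er--Riesz factorization of a positive polynomial,
and the use of the Stone--Weierstrass theorem to separate components by a sign
(see the introduction of \cite{BL}). The lower bound for tori follows the
topological approach to levels of Dai--Lam \cite{DL} and Benoist--Wittenberg
\cite{BW}.

\medskip
The paper is organized as follows. In Section \ref{sec:dense} we describe the
kernel and cokernel of the signature for a dense algebra of continuous
functions. Section \ref{sec:covers} introduces the covers mentioned above.
In Section \ref{sec:tori} we carry out the doubling argument for tori, and
prove the matching lower bound. In Section \ref{sec:regular} we deduce the main
theorem by a generic projection. Section \ref{sec:approx} is concerned with
the approximation of isometries.

Section \ref{sec:W(V)} contains the exponential lower bounds for $W(V)$. We do
not know if the growth for $\theta$ remains exponential when $V$ is required to
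be smooth and projective. Nor do we determine the best constant in the linear
bound for general $V$.

\begin{notations}
Rings are commutative $\R$-algebras. A {\it form} is a nondegenerate symmetric
bilinear form on a finitely generated projective module. We write
$\qf{a_1,\dots,a_r}$ for a diagonal form, $H$ for the hyperbolic plane and
$m\varphi$ for the orthogonal sum of $m$ copies of $\varphi$. The Grothendieck
ring of forms over $B$ is $GW(B)$, and $W(B)$ is its quotient by the hyperbolic
forms. A group {\it has exponent} $e$ if it is killed by $e$, and has
{\it exponent exactly} $e$ if $e$ is the least such positive integer.

The ring $\cR(V)$ is the direct limit of the rings $\cO(U)$, for $U$ Zariski
open in $V$ and containing $V_\R$. Some such $U$ is affine, and $\cR(V)$ is then
the localization of $\cO(U)$ at the functions without real zeros. We write
$C(M)$ for the ring of continuous real functions on a space $M$.
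\end{notations}

\section{Forms over dense algebras}\label{sec:dense}

In this section we reduce the study of the signature to forms of rank one.
The arguments are standard approximation arguments, in the style of
\cite[Ch.\,12 and 15]{BCR}. We need them with an arbitrary compact Hausdorff
space $M$ of parameters.

\begin{definition}
A {\it dense algebra} on $M$ is an $\R$-algebra $B$ together with a
homomorphism $B\to C(M)$, such that the image is dense and every element of $B$
which vanishes nowhere on $M$ is a unit. An element of $B$ is {\it positive} if
it is strictly positive at every point of $M$. We write $N(B)$ for the subgroup
of $GW(B)$ generated by the classes
\[
\qf{g}-\qf{1},\qquad g \text{ positive}.
\]
\end{definition}

We do not assume that $B\to C(M)$ is injective. If $V_\R$ is compact, then
$\cR(V)$ is a dense algebra on $V_\R$ by the Stone--Weierstrass theorem.

An ideal of a dense algebra $B$ with no common zero on $M$ contains a positive
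sum of squares. Hence every maximal ideal of $B$ is the kernel of evaluation at
a point of $M$. It follows that a map between finitely generated projective
$B$-modules is an isomorphism as soon as it is one at every point of $M$.
We denote extension of scalars to $C(M)$ by a subscript $M$. If $P$ is finitely
generated projective, the image of $P$ in $P_M$ is dense.

Since $\varphi\perp-\varphi$ is hyperbolic, every form is an orthogonal summand
of some $r\qf{1,-1}$. Since $\qf{g,-g}\cong\qf{1,-1}$, we also have
\begin{equation}\label{eq:minus}
\qf{-1}\cdot x=-x\qquad\text{for all } x\in N(B).
\end{equation}

\begin{lemma}\label{GramSchmidt}
Let $\varphi$ be a form over a dense algebra $B$. Suppose that $\varphi_M$ has
an orthogonal basis $(v_i)$ with $\varphi(v_i,v_i)=\eps_i=\pm1$. Then $\varphi$
has an orthogonal basis arbitrarily close to $(v_i)$. In particular
$\varphi\cong\qf{\eps_1g_1,\dots,\eps_rg_r}$ with $g_i$ positive.
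\end{lemma}

\begin{proof}
Elements of the underlying module which are close to the $v_i$ form a basis.
The leading principal minors of its Gram matrix are close to $\pm1$, so they
are units of $B$. Now apply the Gram--Schmidt process.
\end{proof}

Sending a form to $([E_+],[E_-])$ identifies $GW(C(M))$ with
$KO(M)\oplus KO(M)$; see \cite[Ch.\,V]{MH}. In the notation of \cite{KSW} this
is the group $GR(M)$, for the trivial involution on $M$. Let $KO_\alg(M)$ be the
image of $K_0(B)\to KO(M)$, and set $Q(B)=KO(M)/KO_\alg(M)$.

\begin{proposition}\label{GW.sequence}
For every dense algebra $B$ there is an exact sequence
\[
0\to N(B)\to GW(B)\to KO(M)\oplus KO(M)\xrightarrow{\ +\ }Q(B)\to0.
\]
\end{proposition}

\begin{proof}
Positive elements are squares in $C(M)$, so $N(B)$ maps to zero. Conversely,
suppose that $[\varphi]-[\psi]$ maps to zero. After adding the same form to
$\varphi$ and $\psi$, we may assume that $\psi=\qf{\eps_1,\dots,\eps_r}$ with
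$\eps_i=\pm1$, and that $\varphi_M\cong\psi_M$. Then $[\varphi]-[\psi]$ lies in
$N(B)$ by Lemma \ref{GramSchmidt} and \eqref{eq:minus}.

The composition $GW(B)\to Q(B)$ is clearly zero. A direct summand $P$ of $B^s$
carries the restriction of $s\qf1$, a form whose class is $([P_M],0)$. It
therefore remains to realize the pairs $(\alpha,-\alpha)$. Write
$\alpha=[E]-r$, with $E$ a subbundle of $M\times\R^s$. The symmetric matrix
which is $+1$ on $E$ and $-1$ on $E^\perp$ can be approximated by a symmetric
matrix over $B$. This gives a form of class $([E],s-[E])$, and we subtract
$r\qf1+(s-r)\qf{-1}$.
\end{proof}

\begin{corollary}\label{W.sequence}
The cokernel of $\gamma:W(B)\to KO(M)$ is $Q(B)/2$. Its kernel fits into an
exact sequence
\[
N(B)\to\ker(\gamma)\to Q(B)[2]\to0,
\]
where $Q(B)[2]$ is the subgroup of $Q(B)$ killed by $2$.
\end{corollary}

\begin{proof}
By Proposition \ref{GW.sequence}, the quotient of $W(B)$ by the image of $N(B)$
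is the group of pairs $(\alpha,\beta)$ with $\alpha+\beta\in KO_\alg(M)$, modulo
the pairs $(\alpha,\alpha)$ with $\alpha\in KO_\alg(M)$. On this quotient
$\gamma$ is $(\alpha,\beta)\mapsto\alpha-\beta$. Its image is
$KO_\alg(M)+2KO(M)$, and its kernel is $Q(B)[2]$.
\end{proof}

\section{Marked covers and the transfer}\label{sec:covers}

Throughout this section, $B$ is a dense algebra on $M$.

\begin{definition}
A {\it marked cover} of $B$ is a $B$-algebra $Z$, free of finite rank as a
$B$-module, together with
\begin{enumerate}
\item[(i)] a $B$-linear map $\tau:Z\to B$ such that $(x,y)\mapsto\tau(xy)$ is
nondegenerate;
\item[(ii)] a homomorphism of $B$-algebras $\sigma:Z\to C(M)$ such that
$\Omega_{Z/B}\otimes_\sigma C(M)=0$.
\end{enumerate}
\end{definition}

Thus $\sigma$ is a continuous real sheet of $\Spec Z$ over $M$, along which
the cover is unramified. No condition is imposed on the other sheets. A tensor
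product of marked covers is a marked cover.

The kernel $I$ of $\sigma:Z_M\to C(M)$ is finitely generated, and (ii) says that
$I=I^2$. Hence there is an idempotent $\eps\in Z_M$ with
\begin{equation}\label{eq:idempotent}
Z_M=C(M)\eps\times(1-\eps)Z_M,\qquad C(M)\eps\cong C(M).
\end{equation}

If $C$ is any $B$-algebra, composing forms with $\tau\otimes1$ gives Scharlau's
transfer $\tau_*:GW(Z\otimes_BC)\to GW(C)$. It is $GW(C)$-linear and natural
in~$C$.

\begin{proposition}\label{transfer}
Let $Z$ be a marked cover of $B$. There are elements $\xi\in GW(Z)$ and
$\nu\in N(B)$ such that
\[
\tau_*(\xi)=\qf1-\qf{-1}-\nu .
\]
\end{proposition}

\begin{proof}
The decomposition \eqref{eq:idempotent} is orthogonal for $\tau(xy)$, and the
first summand is the form $\qf{\tau(\eps)}$. So $\tau(\eps)$ vanishes nowhere,
and there is a unit $b\in B$ with $b\,\tau(\eps)>0$.

Choose $\lambda\in Z$ close to $1-2\eps$ in the Banach algebra $Z_M$. Then
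$\lambda$ is a unit of $Z$, because multiplication by $\lambda$ is invertible at
every point of $M$. In $Z_M$ it is the product of $1-2\eps$ and the square of a
unit. Therefore
\[
(\tau_*\qf{b})_M\cong\qf1\perp\chi
\qquad\text{and}\qquad
(\tau_*\qf{b\lambda})_M\cong\qf{-1}\perp\chi,
\]
where $\chi$ is the form $\tau(bxy)$ on $(1-\eps)Z_M$. Take
$\xi=\qf b-\qf{b\lambda}$ and apply Proposition \ref{GW.sequence}.
\end{proof}

\begin{corollary}\label{descent}
Let $Z$ be a marked cover of $B$, and let $C$ be a $B$-algebra which is a dense
algebra on some compact space. If $y\in N(C)$ vanishes in $GW(Z\otimes_BC)$,
then there is a $\nu\in N(B)$ such that
\[
2y=\nu\cdot y\quad\text{in } GW(C).
\]
\end{corollary}

\begin{proof}
We have $y\cdot\tau_*(\xi)=\tau_*(y\cdot\xi)=0$, and
$(\qf1-\qf{-1})y=2y$ by \eqref{eq:minus}.
\end{proof}

Our supply of marked covers comes from the factorization of a positive
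polynomial according to its roots in the upper and lower half planes. It is
important that the identity below holds over all of $Z$, and not only near the
marked sheet.

\begin{lemma}\label{spectral}
Let $G\in B[X,Y]$ be homogeneous of degree $2m>0$, and positive definite at
every point of $M$. There is a marked cover $Z$ of $B$ such that $G$ is a sum
of two squares of homogeneous polynomials of degree $m$ in $Z[X,Y]$.
\end{lemma}

\begin{proof}
The element $a=G(1,0)$ is positive. The \'etale algebra $Z_1=B[r]/(r^2-a)$ is a
marked cover, with $\tau$ the trace and $\sigma(r)=\sqrt a$. It suffices to find
a marked cover $Z_2$ over which the monic polynomial $G(T,1)/a$ is a sum of two
squares of degree at most $m$; we can then take $Z=Z_1\otimes_BZ_2$.

Consider the generic polynomials
\[
p=T^m+\sum_{i=1}^m p_iT^{m-i},\qquad q=\sum_{i=1}^m q_iT^{m-i},
\]
and write $p^2+q^2=T^{2m}+\sum c_iT^{2m-i}$. This defines a homomorphism
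\[
P=\R[c_1,\dots,c_{2m}]\to P'=\R[p_1,\dots,p_m,q_1,\dots,q_m],
\]
which is graded if $c_i$, $p_i$ and $q_i$ have degree $i$. The origin is the
only common complex zero of the $c_i$, since $(p+iq)(p-iq)=T^{2m}$ forces
$p\pm iq=T^m$. Hence the $c_i$ are a regular sequence, and $P'$ is a finite free
$P$-module.

The graded Artinian ring $P'/(c_1,\dots,c_{2m})$ is a complete intersection. So
it has a homogeneous linear form for which the multiplication pairing is
nondegenerate. Lift this to a homogeneous $P$-linear map $\tau:P'\to P$. The
determinant of $\tau(xy)$ in a homogeneous basis is homogeneous and has a
nonzero constant term, so it is a unit.

Map $P$ to $B$ by the coefficients of $G(T,1)/a$, and set $Z_2=B\otimes_PP'$.
This satisfies (i). At each point of $M$, let $p+iq$ be the monic polynomial
whose roots are the $m$ roots of $G(T,1)$ in the upper half plane. Its
coefficients are continuous on $M$, because there are no real roots. This
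defines $\sigma:Z_2\to C(M)$.

For (ii) we must check that at each point of $M$ the differential
$(\dot p,\dot q)\mapsto2(p\dot p+q\dot q)$ is injective on pairs of polynomials
of degree less than $m$. Now $p$ and $q$ are coprime, since $p+iq$ and $p-iq$
are. If $p\dot p+q\dot q=0$ then $p$ divides $\dot q$, and so
$\dot q=\dot p=0$.
\end{proof}

\section{Exponents for tori}\label{sec:tori}

Let $T$ be the real algebraic circle, viewed as the complement of
$\{X^2+Y^2=0\}$ in $\bP^1$. Thus $\cO(T)$ is the degree zero part of
$\R[X,Y,(X^2+Y^2)^{-1}]$, and $T_\R=\RP^1$. For a dense algebra $B$ on $M$, let
$B\{n\}$ be the localization of $B\otimes\cO(T^n)$ at the elements which vanish
nowhere on $M\times T^n_\R$. It is a dense algebra on $M\times T^n_\R$, and
\[
\R\{n\}=\cR(T^n),\qquad (B\{m\})\{n\}=B\{m+n\}.
\]
The following theorem is the heart of the paper.

\begin{theorem}\label{doubling}
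Let $n$ be a power of $2$. For every dense algebra $B$ and every
$x\in N(B\{n\})$ there is a marked cover $Z$ of $B$ such that
\[
2n\cdot x=0\quad\text{in } GW(Z\otimes_BB\{n\}).
\]
\end{theorem}

\begin{proof}
First suppose that $n=1$. Since we may take tensor products of marked covers,
it is enough to treat $x=\qf g-\qf1$. Multiplying $g$ by the square of its
denominator, we may assume that $g=G(X,Y)/(X^2+Y^2)^m$, with $G$ as in Lemma
\ref{spectral} and $m$ even. By that lemma, $g=a^2+b^2$ in $Z\otimes_BB\{1\}$
for some marked cover $Z$. The matrix
$\left(\begin{smallmatrix}a&-b\\ b&a\end{smallmatrix}\right)$ is then an
isometry $\qf{g,g}\cong\qf{1,1}$.

Now assume the theorem for $n$ and all dense algebras. Set
\[
B'=B\{n\},\qquad C=B'\{n\}=B\{2n\},
\]
and let $x\in N(C)$. By the theorem for $B'$, the element $y=2n\cdot x$ vanishes
in $GW(Z'\otimes_{B'}C)$ for some marked cover $Z'$ of $B'$. By Corollary
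\ref{descent} there is a $\nu\in N(B')$ with $2y=\nu y$, that is,
\begin{equation}\label{eq:double}
4n\cdot x=(2n\cdot\nu)\,x\quad\text{in } GW(C).
\end{equation}
By the theorem for $B$, there is a marked cover $Z$ of $B$ such that
$2n\cdot\nu=0$ in $GW(Z\otimes_BB')$. The right side of \eqref{eq:double}
therefore vanishes in $GW(Z\otimes_BC)$. This proves the theorem for $2n$.
\end{proof}

\begin{corollary}\label{torus.upper}
If $n'\ge n$ is a power of $2$, then $N(\cR(T^n))$ has exponent $2n'$.
\end{corollary}

\begin{proof}
As $\cR(T^n)$ is a retract of $\cR(T^{n'})$, we may assume that $n=n'$. Apply
Theorem \ref{doubling} with $M$ a point and $B=\R$. The marking is a
homomorphism $Z\to\R$, so $\cR(T^n)$ is a retract of $Z\otimes\cR(T^n)$.
\end{proof}

We turn to the lower bound. Put $t_j=X_j/Y_j$ and $s_j=2t_j/(1+t_j^2)$, and
consider the positive function
\begin{equation}\label{eq:g}
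g_n=1+s_1^2+\dots+s_n^2\ \in\ \cO(T^n).
\end{equation}
As $t_j$ runs over the open segment from $-i$ to $i$, the function $s_j$ runs
bijectively over $i\R$, with nonzero derivative. For $\rho>0$, let $S_\rho$ be
the set of points of $T^n(\C)$ with all $t_j$ in this segment and
$\sum s_j^2=-\rho$. It is a sphere of dimension $n-1$, on which complex
conjugation acts as the antipodal map.

\begin{proposition}\label{torus.lower}
The order of $\qf{g_n}-\qf1$ in $W(\cR(T^n))$ is a power of $2$ which is greater
than $n$.
\end{proposition}

\begin{proof}
The order $m$ is a power of $2$ by Corollary \ref{torus.upper}. Along $S_1$ we
have $g_n=0$ and $dg_n\ne0$. Let $D$ be the irreducible component of the smooth
real variety $\{g_n=0,\ dg_n\ne0\}$ whose complex points contain $S_1$. It has no
real points. Taking the second residue along $D$ \cite[Ch.\,IV]{MH}, we see that
$m\qf1=0$ in the Witt ring of the function field of $D$. So there is a rational
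map from $D$ to the quadric $Q\subset\bP^{m-1}$ with equation $\sum x_j^2=0$.
Resolve it to a morphism $D'\to Q$, with $D'$ smooth and $D'\to D$ proper and
birational.

Conjugation acts freely on the complex points of $D$, $D'$ and $Q$. Write
$\bar D$, $\bar D'$ and $\bar Q$ for the quotient manifolds, and $\omega$ for the
class of the double cover in $H^1(-;\Z/2)$. The manifold $\bar Q$ is the
Grassmannian of planes in $\R^m$, and $\omega$ is the class $w_1$ of the
tautological bundle. The orthogonal complement of this bundle has rank $m-2$,
so its class $w_{m-1}$ is zero. In terms of the Stiefel--Whitney roots $a,b$ of
the tautological bundle, this class is
\[
a^{m-1}+a^{m-2}b+\dots+b^{m-1}=(a+b)^{m-1}=\omega^{m-1},
\]
because $m$ is a power of $2$. Thus $\omega^{m-1}=0$ on $\bar Q$, and hence on
$\bar D'$.

The map $\bar D'\to\bar D$ is proper of degree one, so it is injective on
cohomology modulo $2$. Therefore $\omega^{m-1}$ vanishes on $\bar D$, and on its
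subspace $S_1/\pm=\RP^{n-1}$. This forces $m-1\ge n$.
\end{proof}

Combining Proposition \ref{GW.sequence}, Corollary \ref{torus.upper} and
Proposition \ref{torus.lower}, we obtain:

\begin{theorem}\label{torus.exact}
If $n$ is a power of $2$, the kernel of
\[
GW(\cR(T^n))\to KO(T^n_\R)\oplus KO(T^n_\R)
\]
has exponent exactly $2n$. So does its image in $W(\cR(T^n))$.
\end{theorem}

\section{Exponents for regular functions}\label{sec:regular}

For $d\ge1$, let $e(d)$ be the least power of $2$ which is greater than $4d$.
Thus $4d<e(d)\le8d$. Here is our main result.

\begin{theorem}\label{main}
Let $V$ be a quasi-projective variety of dimension $d\ge1$ over $\R$, possibly
singular, such that $V_\R$ is compact.
\begin{enumerate}
\item[(a)] The kernel of $GW(\cR(V))\to KO(V_\R)\oplus KO(V_\R)$ has
exponent $e(d)$.
\item[(b)] The kernel of $\gamma:W(\cR(V))\to KO(V_\R)$ has exponent $2e(d)$,
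and its cokernel has exponent $2$.
\item[(c)] For $V=T^d$, both kernels contain an element of order at least
$e(d)/4$.
\end{enumerate}
\end{theorem}

The proof consists in pulling back any given positive function from a torus
whose dimension is under control.

\begin{proposition}\label{projection}
Let $B$ be a dense algebra in which every positive element is a sum of squares.
Suppose that the finitely generated subalgebras of $B$ have Krull dimension at
most $d$, and set $n=2d+1$. For every positive $g\in B$ there is a homomorphism
$\pi:\cR(T^n)\to B$ and a positive $G\in\cR(T^n)$ with $\pi(G)=g$.
\end{proposition}

\begin{proof}
Choose real numbers $\alpha,\beta$ with $0<\alpha<g<\beta$ on $M$, and write
\[
(g-\alpha)(\beta-g)=h_2^2+\dots+h_r^2
\]
in $B$. Let $W$ be the Zariski closure of the image of
$[1:g:h_2:\dots:h_r]:\Spec B\to\bP^r$. It has dimension at most $d$, and lies on
the quadric
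\[
(x_1-\alpha x_0)(\beta x_0-x_1)=x_2^2+\dots+x_r^2.
\]
The real points of this quadric form a sphere $S$, on which $x_0\ne0$ and
$\alpha\le x_1/x_0\le\beta$. The generic point of each irreducible component of
$W$ is the image of a prime of $B$, and this prime lies in the ideal of a point
of $M$. So each component of $W$ contains a point of $S$.

Let $\Sigma\subset W(\C)$ be the union of the hyperplane sections
\[
ux_0+(1-u)x_1=0,\qquad 0\le u\le1.
\]
These real hyperplanes miss $S$, so none of them contains a component of $W$.
Hence $\Sigma$ is a semialgebraic set of real dimension at most $2d-1$, and it
contains no real point.

We claim that there are real linear forms $a_j,b_j$ $(2\le j\le n)$ such that
$b_j$ has no zero on $S$, and such that no $x\in\Sigma$ satisfies
\begin{equation}\label{eq:real}
\im\big(a_j(x)\overline{b_j(x)}\big)=0\qquad\text{for all } j=2,\dots,n.
\end{equation}
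For a fixed nonreal point $x$, the $j$-th equation is a nontrivial condition on
the pair $(a_j,b_j)$. So \eqref{eq:real} has codimension $2d$ in the space of all
choices. As $\dim\Sigma<2d$, the bad choices form a semialgebraic set of
positive codimension. Thus there is a good choice with every $b_j$ close to
$x_0$, which proves the claim.

Put $(a_1,b_1)=(x_1,x_0)$. The fractions $a_j/b_j$ define elements $t_j\in B$,
with $t_1=g$. Let $\pi$ send $X_j/Y_j$ to $t_j$. It is defined on $\cR(T^n)$,
because elements of $B$ without zeros on $M$ are units. Let
$W'\subset(\bP^1)^n$ be the Zariski closure of the image of $\Spec B$ under
$(t_1,\dots,t_n)$.

We next show that $X_1Y_1>0$ at every real point of $W'$. The equations
$a_j(x)Y_j=b_j(x)X_j$ define a closed subset of $W\times(\bP^1)^n$. Its
projection to $(\bP^1)^n$ is closed, so it contains $W'$. Given a real point of
$W'$, there is therefore an $x\in W(\C)$ such that each $(a_j(x),b_j(x))$ is a
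complex multiple of the real vector $(X_j,Y_j)$. This $x$ satisfies
\eqref{eq:real}, so it is not in $\Sigma$. Consequently $uY_1+(1-u)X_1\ne0$ for
$0\le u\le1$, which means that $X_1Y_1>0$.

Choose real equations $F_1,\dots,F_l$ for $W'$, of a common multidegree
$(m,\dots,m)$. Replacing them by powers, we may assume that they vanish in $B$
when $(X_j,Y_j)=(t_j,1)$. The function
\[
F=\frac{F_1^2+\dots+F_l^2}{\prod_j(X_j^2+Y_j^2)^m}
\]
is nonnegative on $T^n_\R$, its zero set is $W'_\R$, and $\pi(F)=0$. The
functions
\[
G_0=\frac{X_1Y_1}{X_1^2+Y_1^2}\qquad\text{and}\qquad
G_1=\frac{Y_1^2}{X_1^2+Y_1^2}
\]
are strictly positive on $W'_\R$. By compactness, $G_0+cF$ and $G_1+cF$ are
positive on $T^n_\R$ for a large constant $c$. Their quotient $G$ satisfies
$\pi(G)=t_1=g$.
\end{proof}

\begin{corollary}\label{general}
Under the hypotheses of Proposition \ref{projection}, with $d\ge1$, the group
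$N(B)$ has exponent $e(d)$.
\end{corollary}

\begin{proof}
Each generator of $N(B)$ is the image of an element of $N(\cR(T^{2d+1}))$.
Apply Corollary \ref{torus.upper} with $n'=e(d)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The ring $\cR(V)$ is a localization of an affine algebra $A$ of dimension at
most $d$, so its finitely generated subalgebras have dimension at most $d$. If
$g\in A$ is positive, the Positivstellensatz \cite[\S4.4]{BCR} gives $gs=1+t$,
with $s$ and $t$ sums of squares. Then $s$ is a unit of $\cR(V)$, and
$g=s(1+t)/s^2$ is a sum of squares there. It follows that every positive element
of $\cR(V)$ is a sum of squares, and Corollary \ref{general} applies.

Parts (a) and (b) now follow from Proposition \ref{GW.sequence} and Corollary
\ref{W.sequence}. Part (c) is Proposition \ref{torus.lower}, since $e(d)/4$ is
the least power of $2$ greater than $d$.
\end{proof}

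\begin{remark}
Compactness cannot be dropped. The real locus of $\Gm^d$ consists of $2^d$
orthants, one for each ordering of the field $\R((z_1))\cdots((z_d))$. Every
nonzero element of this field has the signs of a real monomial. So the sum of
the signatures of any form over the $2^d$ orthants is divisible by $2^d$. Hence
the cokernel of $\gamma$ for $\cR(\Gm^d)$ is not killed by $2^{d-1}$.
\end{remark}

\section{Approximation of isometries}\label{sec:approx}

Theorem \ref{main} is a statement about stable isometry classes. In this section
we remove the stabilization. Let $\varphi$ and $\psi$ be forms over a dense
algebra $B$ on $M$. An isometry $\varphi_M\to\psi_M$ is called {\it continuous}.
It is {\it regular} if it comes from an isometry over $B$, and
{\it approximable} if it is a uniform limit of regular isometries.

\begin{theorem}\label{approx}
Let $V$ be as in Theorem \ref{main}, and let $u$ be a continuous isometry between
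two forms $\varphi$ and $\psi$ over $\cR(V)$. Then the orthogonal sum of $2e(d)$
copies of $u$ is approximable. In particular
$2e(d)\,\varphi\cong2e(d)\,\psi$ over $\cR(V)$.
\end{theorem}

By Proposition \ref{torus.lower}, more than $d$ copies are needed in general.

\begin{lemma}\label{Cayley}
Let $u:\varphi_M\to\psi_M$ be a continuous isometry.
\begin{enumerate}
\item[(a)] $u$ is approximable if and only if it is homotopic, through
continuous isometries, to a regular isometry.
\item[(b)] If $u\perp\mathrm{id}_\chi$ is approximable for some form $\chi$ over
$B$, then so is $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) An automorphism of $\varphi_M$ close to the identity is a Cayley transform
$(1+s)(1-s)^{-1}$, with $s$ small and skew-adjoint. Such an automorphism is
homotopic to the identity, which gives one implication. It is also approximable,
because $s$ is a limit of skew-adjoint endomorphisms over $B$. An automorphism
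homotopic to the identity is a finite product of such Cayley transforms. This
gives the other implication.

(b) Enlarging $\chi$, we may assume that it is diagonal with entries $\pm1$. By
induction we may assume that it has rank one, with basis vector $x$. Let $v$ be
a regular isometry close to $u\perp\mathrm{id}_\chi$, and set $x'=v(x)$. Then
$x+x'$ is close to $2x$, so the reflection $s_{x+x'}$ in this vector is defined
over $B$. The product $w=s_xs_{x+x'}$ is close to the identity and sends $x'$ to
$x$. Hence $wv$ fixes $x$, and restricts to a regular isometry
$\varphi\to\psi$ close to $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
Write $e=e(d)$. We begin with the case where $u$ is
$\sqrt g:\qf g_M\to\qf1_M$, with $g$ positive. By Theorem \ref{main}(a), we have
$e\qf g\perp rH\cong e\qf1\perp rH$ for some $r$. Let $\Phi$ be the latter form,
and write $g\Phi$ for $\qf g\otimes\Phi$. In a hyperbolic basis,
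$\mathrm{diag}(g,1)$ is an isometry $gH\to H$. So there is a regular isometry
$U:g\Phi\to\Phi$, and then $gU^{-1}$ is a second one.

Over $C(M)$ we have $U=\sqrt g\,\kappa$ and $gU^{-1}=\sqrt g\,\kappa^{-1}$, where
$\kappa$ is an automorphism of $\Phi_M$. Rotating the two summands of
$\Phi\perp\Phi$ shows that $\kappa\perp\kappa^{-1}$ is homotopic to the identity.
So the scalar isometry
\[
\sqrt g:\ g(\Phi\perp\Phi)_M\to(\Phi\perp\Phi)_M
\]
is homotopic to a regular one. On each hyperbolic plane, the path
$\mathrm{diag}(g^t,g^{1-t})$ joins $\sqrt g$ to the regular isometry
$\mathrm{diag}(g,1)$. Use the latter to identify $gH$ with $H$, and cancel the
hyperbolic planes by Lemma \ref{Cayley}. We find that the sum of $2e$ copies of
$u$ is approximable. The same matrices handle $\sqrt g:\qf{-g}_M\to\qf{-1}_M$.

In general, Lemma \ref{Cayley}(b) allows us to assume that
$\psi=\qf{\eps_1,\dots,\eps_r}$ with $\eps_i=\pm1$. Apply Lemma
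\ref{GramSchmidt} to the inverse image under $u$ of the standard basis. We obtain
a basis in which $\varphi=\qf{\eps_1g_1,\dots,\eps_rg_r}$, and in which $u$ is
close to the isometry $\mathrm{diag}(\sqrt{g_i})$. The two are then homotopic,
and we conclude by the first case and Lemma \ref{Cayley}(a).
\end{proof}

\begin{remark}
For example, if $g\in\cR(V)$ is positive, there is a square matrix $U$ of regular
functions, of size at most $16d$, with ${}^tU\,U=g\cdot\mathrm{id}$. Each column
writes $g$ as a sum of at most $16d$ squares. The bounds of
\cite{Pfister, Mahe90} for this number are exponential.
\end{remark}

\section{Exponents for $W(V)$}\label{sec:W(V)}

We now return to the Witt ring of the variety itself. We first recall what we
need from \cite{KSW}. Let $G$ be the group of order $2$, and $L$ its sign
representation. For a space $X$ with involution, the Grothendieck ring $GR(X)$ of
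symmetric forms on Real vector bundles is isomorphic to $KO_G(X)$
\cite[Thm.\,2.2]{KSW}, and $\qf{-1}$ corresponds to $L$. The ring $WR(X)$ is its
quotient by the image of $KR(X)$. In particular $L=-1$ in $WR(X)$. One writes
$WR(V)$ for $WR(V(\C))$.

By \cite[Thm.\,8.4]{KSW}, the kernel and cokernel of $\theta:W(V)\to WR(V)$ have
exponent
\begin{equation}\label{eq:KSW}
4\cdot16^{\lceil(d-2)/8\rceil}.
\end{equation}
By \cite[Thm.\,8.6]{KSW}, those of $\gamma$ are killed by a power of $2$ which
depends only on $d$.

\begin{example}\label{compact.exp}
Let $n=8k>0$, and let $V$ be the complement in $T^n$ of the zeros of the function
$g_n$ of \eqref{eq:g}. Then $V_\R=T^n_\R$, and $\qf{1,-g_n}$ is in the kernel of
$\gamma:W(V)\to KO(V_\R)$. The antipodal sphere $S_2$ lies in $V(\C)$, and
$g_n=-1$ on it. So our class restricts to $2\in WR(S_2)$.

Now $KR(S_2)=\Z$ by \cite[3.8]{Atiyah66}; see also \cite[A.1]{KSW}. The group
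$KO_G(S_2)=KO(\RP^{8k-1})$ is the sum of $\Z$ and a cyclic group of order
$2^{4k-1}$ generated by $L-1$ \cite{Adams}. Dividing by $1+L$ gives
$WR(S_2)=\Z/2^{4k}$, generated by $1$. Thus $\qf{1,-g_n}$ has order at least
$2^{n/2-1}$ in $W(V)$. By Corollary \ref{torus.upper}, its order in $W(\cR(V))$
is less than $4n$.
\end{example}

The class in this example is detected by $WR$. Our last theorem shows that the
factor $16$ in \eqref{eq:KSW}, which comes from the Bott maps of
\cite[App.\,B]{KSW}, cannot be avoided either.

\begin{theorem}\label{theta.sharp}
Let $k\ge1$.
\begin{enumerate}
\item[(a)] For $V=\Gm^{8k}$, the cokernel of $\theta$ has an element of order
$16^k$.
\item[(b)] There is a smooth affine variety of dimension $8k+5$ for which the
kernel of $\theta$ has an element of order $16^k$.
\end{enumerate}
Hence the least exponent valid for all varieties of dimension $d$ is
$2^{d/2+O(1)}$, both for $\ker(\theta)$ and for $\coker(\theta)$.
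\end{theorem}

Set $n=8k$. We identify the unit circle in $\C$, with its conjugation, with the
one-point compactification of $L$, so that $1$ is the origin and $-1$ is the
point at infinity. Let $S$ be the one-point compactification of $L^{\oplus n}$.
Retracting $(\C^\times)^n$ onto a product of circles and passing to the smash
product gives an equivariant map $c:\Gm^n(\C)\to S$. It sends the positive orthant
to the origin, and the other orthants to infinity.

The representation $L^{\oplus n}$ lifts to $\mathrm{Spin}(n)$, because the volume
element of the Clifford algebra has square $1$. By the equivariant Thom
isomorphism \cite[\S6]{Atiyah68}, the group $\widetilde{KO}_G(S)$ is free of rank
one over $\Z[L]/(L^2-1)$, on a Thom class $\beta$. The underlying nonequivariant
class generates $\widetilde{KO}(S^n)=\Z$. The restriction of $\beta$ to the origin
is the difference of the two half-spin representations. Choosing the sign of
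$\beta$ suitably, this is $2^{4k-1}(1-L)$.

\begin{lemma}\label{eta}
Let $z_1,\dots,z_n$ be the coordinates on $\Gm^n$, and set
$\alpha=\prod_j\qf{1,z_j}$. Then $\theta(\alpha)=16^k\,c^*\beta$ in $WR(\Gm^n)$.
\end{lemma}

\begin{proof}
The class $\eta=\qf z-\qf{-1}$ in $KO_G(S^1)$ vanishes at $-1$, and restricts to
$1-L$ at $1$. Its $n$-th external power $\eta^n$ lies in $\widetilde{KO}_G(S)$,
and $\theta(\alpha)$ is the image of $c^*\eta^n$. Write $\eta^n=(a+bL)\beta$. The
underlying nonequivariant class is torsion, because
$\widetilde{KO}(S^1)=\Z/2$. So $a+b=0$. Restricting to the origin gives
\[
2^{8k-1}(1-L)=(1-L)^n=a(1-L)\cdot2^{4k-1}(1-L)=2^{4k}a\,(1-L).
\]
Hence $\eta^n=2^{4k-1}(1-L)\beta$, and it remains to set $L=-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theta.sharp}]
We use Karoubi's theorem that
\[
W(A[z,z^{-1}])=W(A)\oplus\qf zW(A)
\]
for a regular noetherian ring $A$ containing $1/2$; see \cite{OP}. Thus if $U$ is
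smooth and affine, $W(\Gm^n\times U)$ is a free $W(U)$-module on the forms
$\qf{z_I}$, where $z_I$ runs over the squarefree monomials.

(a) The sum of the signatures of $\qf{z_I}$ over the orthants is $0$ or $2^{8k}$.
So this sum is divisible by $2^{8k}$ for every class in the image of $\theta$.
For $c^*\beta$ it equals $2^{4k}$. Together with Lemma \ref{eta}, this shows that
$c^*\beta$ has order $16^k$ in the cokernel.

(b) Let $\Lambda$ be the lens space $S^5/(\Z/2^t)$, and let $\ell$ be its standard
complex line bundle. The square of $x=c_1(\ell)$ generates
$H^4(\Lambda;\Z)=\Z/2^t$. Let $\xi$ be the reduced class of the real bundle
underlying $\ell$, in the finite group $\widetilde{KO}(\Lambda)$. The total Chern
class of $m\xi\otimes\C$ is $1-mx^2$, so the order of $\xi$ is divisible by $2^t$.

By the Nash--Tognoli theorem \cite[Ch.\,14]{BCR}, there is a smooth affine variety
$U$ of dimension $5$ with $U_\R\cong\Lambda$. The kernel and cokernel of
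$W(U)\to KO(\Lambda)$ have an exponent independent of $t$. So for large $t$ the
group $W(U)$ contains an element $u$ of order $16^k$. The class
$\alpha u=\sum_I\qf{z_I}u$ in $W(\Gm^n\times U)$ also has order $16^k$. By Lemma
\ref{eta},
\[
\theta(\alpha u)=c^*\beta\cdot\theta(16^ku)=0.
\]

Finally, a variety is a retract of its product with an affine space, so these
examples give examples in all larger dimensions. The last assertion follows from
this and \eqref{eq:KSW}.
\end{proof}

\end{document}
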